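\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\HFL}{HFL}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\hfl}{\widehat{\HFL}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Theorem~\ref{thm:main}}
\newtheorem*{khthm}{Theorem~\ref{thm:Kh}}

\begin{document}
\title{Every link is a sublink of a link\\ detected by link Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every link in $S^3$ is contained in a hyperbolic link which is detected by link Floer homology. We also show that Khovanov homology and the multivariable Alexander polynomial together detect an alternating link for each 3-connected bipartite planar graph with edge weights at least two.
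\end{abstract}

\section{Introduction}

Link Floer homology $\hfl(L)$ and Khovanov homology $\Kh(L)$ are graded invariants of an oriented link $L\subseteq S^3$ which categorify the multivariable Alexander polynomial and the Jones polynomial. One measure of how much topology they contain is the supply of links that they detect. Reversing every component of a link changes neither invariant. So we say that an invariant \emph{detects} $L$ if each link sharing its value with $L$ is isotopic to $L$ or to its reverse $-L$.

Khovanov homology detects the unknot~\cite{KM}, the torus link $T(2,6)$~\cite{Martin}, and the links $T(2,8)$ and $T(2,10)$~\cite{BD1}. It also recognizes forests of unknots~\cite{XZ}. The proofs in~\cite{Martin,BD1} pass through link Floer homology, which detects $T(2,2n)$ and $T(n,n)$~\cite{BM} and certain cables of the trefoil and the figure eight knot~\cite{BD1}. Further examples are in~\cite{BS,BD2}. The links in these results are quite special. As far as we know, their hyperbolic volumes are bounded and their components come from a short list of knot types. In the other direction, infinitely many knots can share their knot Floer homology~\cite{HW}.

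In this paper we show that the links detected by link Floer homology can be as complicated as one likes.

\begin{mainthm}
Every link $K\subseteq S^3$ is a sublink of a hyperbolic link $L$ such that $\hfl$ detects $L$.
\end{mainthm}

In particular, every knot type occurs as a component of a detected link. The link $L$ has the same exterior as a fully augmented link $L_G$ built from a 3-connected plane graph $G$. Theorem~\ref{thm:Glinks} is a detection result for every such graph, and it provides detected hyperbolic links of arbitrarily large volume.

For Khovanov homology we prove the following. The links $A(G,w)$ are the alternating chainmail links described in Section~\ref{sec:chainmail}.

\begin{khthm}
Let $G$ be a 3-connected bipartite plane graph with edge weights $w_e\geq 2$. Then $\Kh(\,\cdot\,,\Z)$ and the multivariable Alexander polynomial together detect $A(G,w)$.
\end{khthm}

Baldwin and Sivek supplement Khovanov homology with the Alexander polynomial in a similar way to detect the pretzel knots $P(-3,3,2n+1)$~\cite{BS}. We do not know how to remove the Alexander polynomial from Theorem~\ref{thm:Kh}, and we do not prove an analogue of Theorem~\ref{thm:main} for Khovanov homology.

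Like the arguments in~\cite{BM}, the proof of Theorem~\ref{thm:main} extracts surfaces from the Thurston norm. It differs in two ways. The surfaces are assembled into an entire projection sphere, and the argument takes place in the link exterior, so that it applies to other links with the same exterior. We also need a relative form of Polyak's theorem that every closed oriented 3-manifold is surgery on a chainmail link (see~\cite{Agol,MP}), and we include a proof. Theorem~\ref{thm:Kh} combines the use of the Dowlin and Lee spectral sequences in~\cite{Martin} with the characterization of alternating links by Greene and Howie~\cite{Greene,Howie}.

\section{Background}

\subsection{Link Floer homology and the Thurston norm}

Let $L=L_1\cup\dots\cup L_n$ be an oriented link in an integral homology sphere, with $n\geq 2$ and exterior $M$. Write $l_{ij}=\lk(L_i,L_j)$ for $i\neq j$. The meridians $\mu_i$ are a basis of $H_1(M)$, and the longitudes satisfy $\lambda_i=\sum_{j\neq i}l_{ij}\mu_j$. Let $h_1,\dots,h_n$ be the dual basis of $H^1(M)\cong H_2(M,\partial M)$, and let $\|\cdot\|$ be the Thurston norm. We compare the norms of two links by means of these bases.

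For $L\subseteq S^3$, the vector space $\hfl(L)$ has a Maslov grading and one Alexander grading for each component. We work over $\F_2$ until Section~\ref{sec:Kh}. We use three facts due to Ozsv\'ath and Szab\'o.
\begin{itemize}
\item The graded Euler characteristic of $\hfl(L)$ is $\pm\Delta_L\cdot\prod_i(t_i^{1/2}-t_i^{-1/2})$~\cite{OSlinks}.
\item Passing to the mirror image multiplies this Euler characteristic by $(-1)^{n-1}$. This follows from the symmetries in~\cite[Section~8]{OSlinks}.
\item If $L$ is non-split, then $\|h\|+\sum_i|h(\mu_i)|=2\max_s|h(s)|$, where $s$ runs over the Alexander multi-gradings in which $\hfl(L)$ is non-zero~\cite{OSnorm}. This holds over $\Q$ as well; see~\cite{Juhasz} and~\cite[Section~2]{BD1}.
\end{itemize}

Every class in $H_2(M,\partial M)$ that we use has a norm-minimizing representative with no closed components, whose boundary curves on each torus are essential and coherently oriented. Indeed, adjacent boundary curves with opposite orientations can be joined by an annulus without changing the Euler characteristic. We always choose such representatives. The boundary of a representative of $h$ then represents $h(\mu_i)\lambda_i-h(\lambda_i)\mu_i$ on the $i$th torus.

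\subsection{The Alexander polynomial and linking numbers}

Substitute $t_i=e^{\mu_i}$ in $\Delta_L$ and expand in the variables $\mu_i$. The terms of degree less than $n-2$ vanish. Up to sign, the term of degree $n-2$ is
\begin{equation}\label{eq:P}
P_L=\sum_T\ \prod_{ij\in T}l_{ij}\ \prod_i\mu_i^{\deg_T(i)-1},
\end{equation}
where $T$ runs over the trees with vertex set $\{1,\dots,n\}$~\cite{Traldi,Buryak}. We view $P_L$ as an element of the symmetric algebra of $H_1(M;\Q)$. Up to sign it depends only on $M$, because $\Delta_L$ depends only on $M$ up to units.

If we set $\mu_i=0$, only the trees in which $i$ is a leaf contribute. So for $n\geq3$,
\begin{equation}\label{eq:torres}
P_L|_{\mu_i=0}=\lambda_i\cdot P_{L\setminus L_i}.
\end{equation}
The symmetry $l_{ij}=l_{ji}$ is equivalent to
\begin{equation}\label{eq:sym}
\sum_i\mu_i\wedge\lambda_i=0\quad\text{in }\Lambda^2H_1(M;\Q).
\end{equation}

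\subsection{Khovanov homology}

The rank of reduced Khovanov homology over $\F_2$ is half the rank of $\Kh(L,\F_2)$~\cite{Shumakovitch}. Combined with Dowlin's spectral sequence~\cite{Dowlin}, this gives
\begin{equation}\label{eq:dowlin}
\rk\hfl(L;\Q)\leq 2^{n-1}\rk\widetilde{\Kh}(L,\Q)\leq 2^{n-2}\rk\Kh(L,\F_2).
\end{equation}
Suppose $L$ is non-split and alternating. Then $\Kh(L,\Q)$ lies on two adjacent diagonals~\cite{Lee}, and $\rk\Kh(L,\F_2)=2\det L$~\cite{MO}. Also $\hfl(L)$ has rank $2^{n-1}\det L$, with no cancellation in its Euler characteristic~\cite{OSlinks}.

Lee's spectral sequence starts at $\Kh(L,\Q)$ and has differentials of bidegree $(1,4k)$ with $k\geq1$. Its limit has one generator for each sublink $L_I\subseteq L$, in homological grading $2\lk(L_I,L\setminus L_I)$~\cite{Lee}.

\subsection{Chainmail links}\label{sec:chainmail}

Let $G=(V,E)$ be a simple graph embedded in the standard sphere $S^2\subseteq S^3$, and let $r$ be the reflection of $S^3$ in this sphere. Draw the vertices as disjoint disks and the edges as disjoint arcs joining their boundaries. The link $L_G$ has two kinds of components.
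\begin{itemize}
\item For each vertex $v$, the \emph{circle} $C_v$ is the boundary of the corresponding disk, oriented counterclockwise.
\item For each edge $e$, the \emph{ring} $R_e$ is the boundary of a thin disk perpendicular to $S^2$, which meets $S^2$ in a slight extension of $e$.
\end{itemize}
The reflection $r$ preserves each component of $L_G$. An orientation of $R_e$ lets us label the ends of $e$ as $e^\pm$ so that $\lk(R_e,C_{e^\pm})=\pm1$. All other linking numbers vanish. We write $x_v$ and $y_e$ for the meridians of $C_v$ and $R_e$. Their longitudes are
\[
s_v=\sum_{e^+=v}y_e-\sum_{e^-=v}y_e\qquad\text{and}\qquad d_e=x_{e^+}-x_{e^-}.
\]

Given positive integer weights $w_e$, put $w_e$ full twists in the two strands passing through each $R_e$, and then delete the rings. Choose the direction of twisting so that $\lk(C_{e^+},C_{e^-})=w_e$. The result is the \emph{alternating chainmail link} $A(G,w)$. It has an alternating diagram with $2\sum w_e$ crossings, whose Tait graph is $G$ with each edge $e$ replaced by $2w_e$ adjacent parallel edges.

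Suppose now that $G$ is 3-connected. This diagram is then prime and twist-reduced, so its full augmentation $L_G$ is hyperbolic~\cite{Purcell}. The volume of $L_G$ is at least $2v_8(|E|-1)$, where $v_8$ is the volume of the regular ideal octahedron~\cite{FKP}. By Whitney's theorem, the embedding of $G$ in $S^2$ is unique up to homeomorphisms of $S^2$~\cite{Whitney}.

Assign a non-zero slope in $\Q\cup\{\infty\}$ to each component of $L_G$, and suppose that the resulting surgery is $S^3$. We call the union of the cores of the surgery solid tori, with any orientation, a \emph{$G$-link}. A $G$-link has $|V|+|E|$ components and the same exterior as $L_G$. For example, $L_G$ is a $G$-link, and so is any link obtained from it by twisting along the rings.

\section{Link Floer homology detects a link containing any given link}

In this section we prove the main theorem, together with the more precise statement behind it.

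\begin{thm}\label{thm:main}
Every link $K\subseteq S^3$ is a sublink of a hyperbolic link $L$ such that $\hfl$ detects $L$.
\end{thm}

\begin{thm}\label{thm:Glinks}
Let $G$ be a simple 3-connected plane graph and let $L$ be a $G$-link. If $\hfl(L')\cong\hfl(L)$, then $L'$ is isotopic to $\pm L$ or to the mirror image of $\pm L$. If $L$ has an even number of components, then $\hfl$ detects $L$.
\end{thm}

Both theorems are consequences of the next three propositions. In the first two, $G$ is simple and 3-connected.

\begin{prop}\label{prop:linking}
Let $L$ be a $G$-link, and let $L'\subseteq S^3$ be a link with the same multivariable Alexander polynomial. Then $L'$ is non-split, and there is a sign $c=\pm1$ such that $\lk(L'_i,L'_j)=c\lk(L_i,L_j)$ for all $i\neq j$.
\end{prop}

\begin{prop}\label{prop:rigid}
Let $N$ be an oriented link in an oriented integral homology sphere $Y$, with components indexed by $V\cup E$. Suppose that $N$ has irreducible exterior, and that $N$ has the same linking numbers and Thurston norm as $L_G$. Then there is an orientation-preserving homeomorphism $Y\to S^3$ taking each component of $N$ to the corresponding component of $L_G$.
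\end{prop}

\begin{prop}\label{prop:universal}
For every link $K\subseteq S^3$ there is a simple plane graph $G$ and a surgery on $L_G$, with slopes in $\{1,-1,\infty\}$, which yields $S^3$ and turns some of the circles of slope $\infty$ into $K$.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:Glinks} from Propositions~\ref{prop:linking}, \ref{prop:rigid} and~\ref{prop:universal}]
We begin with Theorem~\ref{thm:Glinks}. Let $M$ and $M'$ be the exteriors of $L$ and $L'$, and identify their first homology groups by matching meridians. The two links have the same Alexander polynomial, so Proposition~\ref{prop:linking} applies. Both links are non-split, so they also have the same Thurston norm. Replacing $L'$ by its mirror image if necessary, we may assume that they have the same linking numbers.

On the $i$th torus of $\partial M$, the meridian and longitude of $L_G$ are obtained from those of $L$ by a matrix in $SL_2(\Z)$. Apply the same matrix to the meridian and longitude of $L'_i$ to obtain curves $\mu_i^*,\lambda_i^*\subseteq\partial M'$. Since the linking numbers of $L$ and $L'$ agree, these curves represent the same homology classes as the meridians and longitudes of $L_G$. Filling $M'$ along all the $\mu_i^*$ therefore gives a homology sphere $Y$. The cores form a link $N$ with the linking numbers and Thurston norm of $L_G$. Its exterior $M'$ is irreducible because $L'$ is non-split.

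Proposition~\ref{prop:rigid} gives an orientation-preserving homeomorphism $M'\to M$. It takes $(\mu_i^*,\lambda_i^*)$ to the corresponding meridian and longitude of $L_G$, multiplied by a sign $\epsilon_i$. It preserves linking numbers and $G$ is connected, so all the $\epsilon_i$ are equal. The homeomorphism thus takes the meridians of $L'$ to those of $\pm L$, and so $L'$ is isotopic to $\pm L$.

If the number of components is even, the mirror image of $\pm L$ has the opposite Euler characteristic to $L$. This Euler characteristic is non-zero by the first paragraph of the proof of Proposition~\ref{prop:linking}. So the mirror image cannot occur, which proves Theorem~\ref{thm:Glinks}.

For Theorem~\ref{thm:main}, take the graph and the surgery from Proposition~\ref{prop:universal}. Add vertices and edges until $G$ is a simple triangulation of $S^2$ with at least four vertices, and give the new components slope $\infty$. Now $G$ is 3-connected. The resulting $G$-link contains $K$, is hyperbolic, and has $|V|+|E|=4|V|-6$ components. This number is even, so Theorem~\ref{thm:Glinks} applies.
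\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linking}]
For a connected simple graph $H$, set
\[
P_H=\sum_T\ \prod_{e\in T}y_e\ \prod_{e\notin T}d_e\ \prod_v x_v^{\deg_T(v)-1},
\]
where $T$ runs over the spanning trees of $H$. In a tree that contributes to~\eqref{eq:P} for $L_G$, each ring is joined either to both of its circles or to just one. The rings of the first kind form a spanning tree of $G$, and summing over the two choices for a ring of the second kind gives a factor $d_e$. Hence $P_{L_G}=\pm P_G$. Identifying the meridians of $L'$ with those of $L$, we get $P_{L'}=\pm P_L=\pm P_G\neq0$. In particular the Alexander polynomial is non-zero, so $L'$ is non-split.

We claim that $P_H$ is irreducible when $H$ is 2-connected with at least three vertices. Suppose $P_H=AB$. Each variable $y_e$ has degree one in $P_H$, so it occurs in exactly one factor. The polynomial $P_H$ is homogeneous in the $y$ variables, and so $A$ is too. All spanning trees therefore contain the same number of edges whose variables occur in $A$. Any two edges $e,f$ lie on a common cycle, so there are spanning trees of the form $T$ and $T-e+f$. It follows that all the $y$ variables occur in the same factor, say $B$. Then $A$ divides every coefficient $\prod_{e\notin T}d_e\prod_vx_v^{\deg_T(v)-1}$. These coefficients have no common factor, since each edge lies in some spanning tree and each vertex is a leaf of some spanning tree. This proves the claim.

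Because $G$ is 3-connected, the claim applies to $G-e$ and to $G-v$. Their polynomials have degree greater than one, so they have no linear factors. We use this to find the linear factors of $P_G|_{\mu_i=0}$, where $\mu_i$ is a meridian of $L$. There are two cases.

\medskip\noindent\emph{The case where $i$ is an edge $e$}

The surgery slope is non-zero, so the equation $\mu_e=0$ reads $y_e=kd_e$ for some $k\in\Q$. Write $P_G=d_eP_{G-e}+y_eR$, where $R$ has lower degree in the $y$ variables than $P_{G-e}$ does. Then
\[
P_G|_{\mu_e=0}=d_e\,(P_{G-e}+kR).
\]
If the second factor had a linear factor, then its part of top degree in the $y$ variables would be a linear factor of $P_{G-e}$. So the restriction is non-zero, and up to scale its only linear factor is $d_e$.

\medskip\noindent\emph{The case where $i$ is a vertex $v$}

Now $\mu_v=0$ reads $x_v=ks_v$. Orient the rings at $v$ so that $e^+=v$ for each of them. Grade polynomials by their degree in the variables $y_f$ for which $f$ does not meet $v$. The part of $P_G$ of top degree comes from the trees in which $v$ is a leaf. It equals $P_{G-v}$ times
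\[
\sum_{e}y_e(x_v-d_e)\prod_{e'\neq e}d_{e'}=x_v\sum_ey_e\prod_{e'\neq e}d_{e'}-s_v\prod_ed_e,
\]
where $e$ and $e'$ run over the edges at $v$. So the part of $P_G|_{\mu_v=0}$ of top degree is
\[
P_{G-v}\cdot s_v\cdot B,\qquad\text{where}\quad B=k\sum_ey_e\prod_{e'\neq e}d_{e'}-\prod_ed_e.
\]
The forms $y_e$ and $d_e$ for the edges at $v$ are linearly independent modulo $\mu_v$. If $k\neq0$, then $B$ has degree one in the $y_e$ and its coefficients have no common factor. So $B$ is irreducible, of degree at least three. If $k=0$, then $B=\pm\prod x_u$, where $u$ runs over the neighbors of $v$.

The top degree part of a linear factor of $P_G|_{\mu_v=0}$ must divide $P_{G-v}s_vB$. Hence it involves none of the $y_f$, and it equals the whole factor. So the restriction is non-zero, and up to scale its linear factors are $s_v$ and, when $k=0$, possibly some of the $x_u$.

\medskip
Let $\lambda_i$ and $\lambda_i'$ be the longitudes of $L$ and $L'$. The element $\omega_i=\mu_i\wedge\lambda_i$ does not depend on the choice of an oriented basis for the $i$th torus. Thus $\omega_e=y_e\wedge d_e$ and $\omega_v=x_v\wedge s_v$. By~\eqref{eq:torres}, $\lambda_i'$ is a linear factor of $P_G|_{\mu_i=0}$. The two cases show that $\mu_i\wedge\lambda_i'=c_i\omega_i$ for some $c_i\neq0$, with one possible exception: for a vertex $v$, the element $\mu_v\wedge\lambda_v'$ might be a multiple of $x_v\wedge x_u$. In the exceptional situation set $c_v=0$.

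Apply~\eqref{eq:sym} to $L'$. When $v$ is an end of $e$, the coefficient of $y_e\wedge x_v$ is $\pm(c_e-c_v)$, so $c_v=c_e\neq0$. The exception therefore never occurs. Since $G$ is connected, all the $c_i$ equal one number $c$. Neither $\lambda_i$ nor $\lambda'_i$ has a $\mu_i$ term, so $\lambda_i'=c\lambda_i$. Finally, \eqref{eq:P} gives $P_{L'}=c^{n-1}P_L$, and so $c=\pm1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Let $M$ be the exterior of $N$. We name the components, meridians and longitudes of $N$ as we did for $L_G$. The plan is to find three kinds of planar surfaces in $M$, put them in standard position, and build a sphere from them.

In the exterior of $L_G$, the class $h_e$ is represented by a twice-punctured disk. The class $h_v$ is represented by a disk with $\deg v$ punctures. The class $\sum_vh_v$ is represented by the complement in $S^2$ of the vertex disks. So
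\[
\|h_e\|\leq1,\qquad \|h_v\|\leq\deg v-1,\qquad \Big\|\sum_vh_v\Big\|\leq|V|-2.
\]
Choose norm-minimizing surfaces $E_e$, $D_v$ and $F$ for these classes in $M$. The linking numbers determine their boundaries.
\begin{itemize}
\item $\partial E_e$ is a longitude of $R_e$ and one meridian of each of $C_{e^+}$ and $C_{e^-}$.
\item $\partial D_v$ is a longitude of $C_v$ and one meridian of each ring at $v$.
\item $\partial F$ is one longitude of each circle.
\end{itemize}
In each case, no proper non-empty collection of the boundary curves is null-homologous in $M$. For $F$ this uses that $G$ is connected. So each surface is connected, and the bounds above force it to be planar. It also follows that a simple closed curve on one of these surfaces is null-homologous in $M$ only if it bounds a disk on that surface.

Suppose that two of the surfaces meet in a null-homologous circle. We can take such a circle that is innermost on the first surface, and replace the disk it bounds in the second by a parallel copy of the innermost disk. We call this a \emph{disk exchange} on the second surface. It reduces the number of intersection circles and does not change the boundary.

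\medskip\noindent\emph{Making the $E_e$ disjoint}

We add the surfaces one at a time, with their boundaries disjoint. Suppose that the surfaces added so far are pairwise disjoint and that $E_f$ is next. Remove the null-homologous intersection circles by disk exchanges on $E_f$.

A remaining circle of $E_e\cap E_f$ is boundary parallel in both pairs of pants. Its class lies in both $\{\pm d_e,\pm x_{e^+},\pm x_{e^-}\}$ and $\{\pm d_f,\pm x_{f^+},\pm x_{f^-}\}$. Since $G$ is simple, the class is $\pm x_v$ for a common end $v$. So on both surfaces the circle cuts off an annulus that ends on a meridian of $C_v$. Choose the circle outermost on $E_e$, and replace the annulus in $E_f$ by a parallel copy of the annulus in $E_e$. This gives a pair of pants with the same boundary slopes and fewer intersections. Repeating this makes all the $E_e$ disjoint.

\medskip\noindent\emph{Positioning $F$}

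Arrange that $\partial F$ meets each meridian in $\bigcup_e\partial E_e$ once. Then $F\cap E_e$ consists of circles and one arc $\alpha_e$, which joins the two meridians in $\partial E_e$. Closed curves on $F$ have classes in the span of the $y$ variables, while closed curves on $E_e$ have classes in the span of the $x$ variables. So the circles are null-homologous, and we remove them by disk exchanges on $F$.

Collapse each boundary component of $F$ to a point. The arcs $\alpha_e$ then give an embedding of $G$ in a sphere. Because $G$ is 2-connected, every face of this embedding is a disk bounded by a cycle. Thus each component of $F\setminus\bigcup_e\alpha_e$ is a disk that meets any given component of $\partial F$ in at most one interval.

\medskip\noindent\emph{Making each $D_v$ disjoint from $F$}

Fix $v$. By the same homological argument, we can arrange that $D_v$ misses $E_e$ when $e$ does not meet $v$, and meets $E_e$ in a single arc $\beta_e$ otherwise. The arc $\beta_e$ runs from the meridian of $C_v$ to the longitude of $R_e$. In a pair of pants there is only one isotopy class of embedded arc joining two given boundary components. So, after moving $D_v$ by an isotopy that preserves each $E_e$, we may assume that $\beta_e\cap\alpha_e=\emptyset$. Now $D_v\cap F$ is disjoint from all the $E_e$.

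The meridians in $\bigcup_e\partial E_e$ cut the torus around $C_v$ into annuli. Each of $\partial F$ and $\partial D_v$ crosses each annulus in one spanning arc. Isotope $D_v$, away from the $E_e$, so that these arcs intersect minimally. Then all the intersection points in any one annulus have the same sign.

An arc of $D_v\cap F$ would lie in one component of $F\setminus\bigcup_e\alpha_e$. Both of its endpoints would then lie in the same annulus. This is impossible, since the endpoints of an arc of intersection have opposite signs. So $D_v\cap F$ consists of circles. Each circle lies in a component of $F\setminus\bigcup_e\alpha_e$, and hence is null-homologous. Disk exchanges on $D_v$ now make it disjoint from $F$.

\medskip\noindent\emph{Building the sphere}

Extend the surfaces over the tubular neighborhood of $N$, keeping their names. Now $F$ is a planar surface in $Y$ bounded by the circles. Each $D_v$ is a disk bounded by $C_v$ whose interior misses $F$. Ignoring the rings, we make the $D_v$ pairwise disjoint by an innermost disk argument. Then $S=F\cup\bigcup_vD_v$ is an embedded sphere.

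The $E_e$ are now disjoint disks bounded by the rings. The disk $E_e$ meets $F$ in the arc $\alpha_e$, and it meets the circles only at the endpoints of $\alpha_e$. Shrinking $R_e$ within $E_e$ to the boundary of a small neighborhood of $\alpha_e$ is therefore an isotopy of $N$. After this isotopy, $N$ lies in a bicollar $S\times[-1,1]$. It is the link obtained from our embedding of $G$ in $S$ by the construction of Section~\ref{sec:chainmail}.

The exterior is irreducible, so each of the spheres $S\times\{\pm1\}$ bounds a ball disjoint from $N$. Hence $Y\cong S^3$. By Whitney's theorem there is a homeomorphism $(Y,N)\to(S^3,L_G)$ that respects the labels. Composing with $r$ if necessary makes it preserve orientation.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:universal}]
We realize the gluing map of a Heegaard splitting one Dehn twist at a time. Fix $g\geq1$. A \emph{presentation} consists of the following.
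\begin{itemize}
\item A simple plane graph $G$, with a slope in $\{1,-1,\infty\}$ on each component of $L_G$.
\item Distinct circles $O_1,\dots,O_g$ of $L_G$, each of slope $\infty$.
\item A star $\tau\subseteq S^2$ with $g$ legs in cyclic order, whose $i$th leg ends on $O_i$, and which is otherwise disjoint from the vertex disks and edges.
\end{itemize}
Let $H$ be a thin $r$-invariant regular neighborhood of $\Gamma=\tau\cup O_1\cup\dots\cup O_g$. It is a standard handlebody, and we identify $\partial H$ with a fixed surface $\Sigma$. Performing the surgery and removing $H$ gives a 3-manifold $X$ with a marking $f\colon\Sigma\to\partial X$. We call such a pair $(X,f)$ \emph{presentable}.

Let $\mathcal M$ be the set of $\phi$ in the mapping class group $\Mod(\Sigma)$ such that $(X,f\phi)$ is presentable whenever $(X,f)$ is. This set is closed under composition, and we will show that it is all of $\Mod(\Sigma)$.

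Let $m_i,\ell_i\subseteq\Sigma$ be the meridian and longitude of $O_i$, and let $W_i\subseteq\Sigma$ be the one-holed torus that they fill. Take an arc in $H\cap S^2$ that runs beside $\tau$ from the $i$th hole to the next, and let $b_i$ be the boundary of the disk in $H$ perpendicular to $S^2$ along this arc. The Dehn twists about the curves $m_i$, $\ell_i$ and $b_i$ generate $\Mod(\Sigma)$~\cite{Lickorish}.

Suppose that $\gamma\subseteq\Sigma$ bounds a disk in $H$. Push $\gamma$ slightly into $H$, perform $\pm1$ surgery on it, and replace $H$ by a thinner neighborhood of $\Gamma$. This changes the marking by a Dehn twist $T_\gamma^{\pm1}$, and both signs can be obtained.

\medskip\noindent\emph{Twists about $m_i$}

Add a new vertex of slope $\infty$ next to $O_i$, joined to $O_i$ by a short edge. The ring on this edge is a pushed-in copy of $m_i$. So $T_{m_i}^{\pm1}\in\mathcal M$.

\medskip\noindent\emph{Twists about $\ell_i$}

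Place a small new circle $O'$ on the $i$th leg of $\tau$, inside $H$. Use the part of the leg between $O_i$ and $O'$ as a new edge, with ring $R$. Give both $O_i$ and $R$ slope $1$, and let $O'$ take over the role of $O_i$. This is a new presentation, with spine $\Gamma'\subseteq H$.

The curves $O_i$, $R$ and $O'$ lie in the $i$th solid torus summand $U$ of $H$. The ring $R$ is a meridian of the core $O_i$ of $U$. After integral surgery on $O_i$, the manifold $U$ is again a solid torus. Its core is now $R$, and the leg still runs radially out to $\partial U$. Likewise $O'$ is a meridian of $R$. So after both surgeries $U$ is a solid torus with core $O'$, and the remaining leg is a radial arc. It follows that the region between $\partial H$ and the neighborhood of $\Gamma'$ is a product. The new presentation therefore has the same $X$, with its marking changed by a fixed class $\phi\in\Mod(W_i)$. So $\phi\in\mathcal M$. Using slope $-1$ on both curves gives the mirror image of this construction, so $r\phi r\in\mathcal M$ as well.

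In the homology of this product region, the surgery on $O_i$ makes the meridian of $R$ equal to $\pm\ell_i$ modulo $m_i$. The surgery on $R$ does the same for the meridian of $O'$. So $\phi(m_i)$ meets $m_i$ once. We can therefore choose $a\in\Z$ such that $\psi=T_{m_i}^a\phi$ acts on $H_1(W_i)$ with trace zero. Both $\psi$ and $r\psi r=T_{m_i}^{-a}\,r\phi r$ lie in $\mathcal M$.

The kernel of $\Mod(W_i)\to SL_2(\Z)$ is generated by the boundary twist $T_\partial$~\cite{FM}. So $\psi^4=T_\partial^k$ for some $k$, and then $(r\psi r)^4=T_\partial^{-k}$. Thus $\psi^{-1}=\psi^3(r\psi r)^4$ lies in $\mathcal M$, and so does $T_{\psi(m_i)}^{\pm1}=\psi T_{m_i}^{\pm1}\psi^{-1}$. Twists about two curves that meet once generate $\Mod(W_i)$. Hence $T_{\ell_i}^{\pm1}\in\mathcal M$.

\medskip\noindent\emph{Twists about $b_i$}

First carry out the moves that realize $\psi^4(r\psi r)^4=1$. This leaves the marking unchanged, and it replaces $O_i$ by a circle that is not adjacent to $O_{i+1}$. Now add an edge from $O_i$ to $O_{i+1}$ running beside $\tau$. The graph is still simple, and the new ring is a pushed-in copy of $b_i$. So $T_{b_i}^{\pm1}\in\mathcal M$.

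\medskip
We have shown that $\mathcal M=\Mod(\Sigma)$. The graph with $g$ vertices and no edges presents a handlebody, so a handlebody with any marking is presentable.

Let $K$ have $k$ components. Choose a Heegaard splitting of its exterior with all the boundary tori on one side. This gives a Heegaard splitting $S^3=X\cup H$ of some genus $g$, in which $(H,K)$ is homeomorphic to the standard handlebody with the curves $O_1\cup\dots\cup O_k$. A presentation of $X$ with the induced marking is the required surgery description.
\end{proof}

\section{Khovanov homology and the Alexander polynomial detect chainmail links}\label{sec:Kh}

In this section we use Greene's theorem~\cite[Theorem~1.1]{Greene} in the following form. If a non-split link in $S^3$ bounds a positive definite surface and a negative definite surface, then these are the two chessboard surfaces of an alternating diagram.

\begin{thm}\label{thm:Kh}
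Let $G$ be a 3-connected bipartite plane graph with edge weights $w_e\geq 2$. Then $\Kh(\,\cdot\,,\Z)$ and the multivariable Alexander polynomial together detect $A(G,w)$.
\end{thm}

Write $A=A(G,w)$, $n=|V|$ and $c=2\sum_ew_e$. Let $L$ be a link with the same Khovanov homology and multivariable Alexander polynomial as $A$. The theorem is a consequence of the next two propositions.

\begin{prop}\label{prop:norm}
Let $(G',w')$ be any connected weighted simple plane graph with at least two vertices. Set $w'_{uv}=0$ when $u$ and $v$ are not adjacent, and let $\delta_v=\sum_uw'_{uv}$. In the exterior of $A(G',w')$, for $u\neq v$,
\[
\|h_v\|=\delta_v-1\qquad\text{and}\qquad\|h_u\|+\|h_v\|-\|h_u+h_v\|=\max(2w'_{uv}-2,0).
\]
\end{prop}

\begin{prop}\label{prop:alternating}
The link $L$ has the same Thurston norm as $A$. It is isotopic to $\pm A(G',w')$ for some connected weighted simple plane graph $(G',w')$.
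\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:Kh} from Propositions~\ref{prop:norm} and~\ref{prop:alternating}]
Identify the vertices of $G$ and $G'$ using the order of the components. Comparing norms shows that the weighted degrees $\delta_v$ of the two graphs agree, and that $w'_{uv}=w_{uv}$ whenever $w_{uv}\geq2$. These edges already account for every $\delta_v$, so $G'$ has no other edges. By Whitney's theorem the two embeddings agree up to a homeomorphism of $S^2$. Reflecting the plane graph has the effect of turning the chainmail link over and reversing it. So $L$ is isotopic to $\pm A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:norm}]
A surface representing $h_v$ has $\delta_v+1$ boundary curves. It is connected, because no proper non-empty collection of these curves is null-homologous. So $\|h_v\|\geq\delta_v-1$, and the punctured vertex disk attains this bound.

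A surface representing $h_u+h_v$ has one boundary curve on each of $C_u$ and $C_v$, together with $\delta_u+\delta_v-2w'_{uv}$ meridians of other circles. For the same homological reason, it is connected if $w'_{uv}>0$, and it has at most two components if $w'_{uv}=0$. So $\|h_u+h_v\|$ is at least $\delta_u+\delta_v-2w'_{uv}$ in the first case, and at least $\delta_u+\delta_v-2$ in the second. The first bound is attained by puncturing the twisted annulus bounded by $C_u\cup C_v$. The second is attained by the two vertex disks.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alternating}]
By~\eqref{eq:dowlin}, the rank of $\hfl(L;\Q)$ is at most $2^{n-1}\det A$. This number is the sum of the absolute values of the coefficients of its Euler characteristic. So there is no cancellation, and $\hfl(L;\Q)$ is supported in the same Alexander gradings as $\hfl(A;\Q)$. Also $\det L=\det A\neq0$, so $L$ is non-split and its Seifert surfaces are connected. Hence $L$ and $A$ have the same Thurston norm.

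Since $\Kh(L,\Q)$ lies on two adjacent diagonals, only the first differential in Lee's spectral sequence can be non-zero. It maps the lower diagonal in homological grading $i$ to the upper diagonal in grading $i+1$. Lee homology vanishes in odd gradings, so each of these maps is injective or surjective according to the parity of $i$. The ranks of Lee homology are therefore determined by $\Kh(L,\Q)$. The bipartition of $G$ gives a Lee generator of $A$ in grading $c$. So $L$ has a sublink $L_I$ with
\[
\lk(L_I,L\setminus L_I)=c/2.
\]
Let $L^*$ be the result of reversing $L_I$. By Murasugi's formula~\cite{Murasugi}, the signatures of $L$ and $L^*$ differ by $c$.

The link $A$ bounds a planar Seifert surface, namely the chessboard surface that does not contain the vertex disks. So $L$ bounds a Seifert surface $F$ with $b_1(F)\leq n-1$. For any choice of signs, Proposition~\ref{prop:norm} gives
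\[
\Big\|\sum_v\pm h_v\Big\|\leq\sum_v(\delta_v-1)=c-n.
\]
So $L^*$ bounds a Seifert surface $F^*$ with $b_1(F^*)\leq c-n+1$. Now
\[
c=|\sigma(L)-\sigma(L^*)|\leq b_1(F)+b_1(F^*)\leq c.
\]
Equality holds throughout, so $F$ and $F^*$ are definite of opposite signs and $|\sigma(L)|=n-1$. By Greene's theorem they are the chessboard surfaces of an alternating diagram of $L$. This diagram has $c$ crossings, and $F^*$ is made from $n$ of its regions. The diagram is reduced, because the Jones polynomial of $L$ has span $c$.

Apply flypes to make the diagram twist-reduced. This preserves the number of regions of each color. The Tait graph on the $n$ regions has a Goeritz matrix of size $n-1$, which presents the first homology of the branched double cover of $L$. With $\F_2$ coefficients this homology has rank $n-1$, so the Goeritz matrix is zero modulo $2$. Any two vertices of the Tait graph are therefore joined by an even number of edges. These edges are adjacent because the diagram is twist-reduced. So, as an unoriented link, $L$ is some $A(G',w')$ or its mirror image.

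It remains to determine the orientation and chirality. The absolute values of the linking numbers of $L$ sum to $c/2=\lk(L_I,L\setminus L_I)$. So $G'$ is bipartite, with $I$ as one of its parts, and all the linking numbers of $L$ are non-negative. Up to overall reversal there are two possibilities. Either $L=A(G',w')$, or $L$ is the mirror image of $A(G',w')$ with $L_I$ reversed. In the second case, the chessboard surface containing the vertex disks is a definite Seifert surface for $L$, so $|\sigma(L)|=c-n+1$. This is impossible, because $|\sigma(L)|=n-1$ and $c>2n-2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I.~Agol, \emph{Chainmail links and L-spaces}, arXiv:2306.10918.

\bibitem{BS} J.~A. Baldwin and S.~Sivek, \emph{Floer homology and non-fibered knot detection}, arXiv:2208.03307.

\bibitem{BD1} F.~Binns and S.~Dey, \emph{Rank bounds in link Floer homology and detection results}, arXiv:2201.03048.

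\bibitem{BD2} F.~Binns and S.~Dey, \emph{Floer homology, clasp-braids and detection results}, arXiv:2405.11224.

\bibitem{BM} F.~Binns and G.~Martin, \emph{Knot Floer homology, link Floer homology and link detection}, arXiv:2011.02005.

\bibitem{Buryak} A.~Buryak, \emph{First non-zero terms for the Taylor expansion at 1 of the Conway potential function}, Moscow Univ. Math. Bull. 66 (2011).

\bibitem{Dowlin} N.~Dowlin, \emph{A spectral sequence from Khovanov homology to knot Floer homology}, J. Amer. Math. Soc. 37 (2024).

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FKP} D.~Futer, E.~Kalfagianni and J.~S. Purcell, \emph{Dehn filling, volume, and the Jones polynomial}, J. Differential Geom. 78 (2008).

\bibitem{Greene} J.~E. Greene, \emph{Alternating links and definite surfaces}, Duke Math. J. 166 (2017).

\bibitem{HW} M.~Hedden and L.~Watson, \emph{On the geography and botany of knot Floer homology}, Selecta Math. 24 (2018).

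\bibitem{Howie} J.~A. Howie, \emph{A characterisation of alternating knot exteriors}, Geom. Topol. 21 (2017).

\bibitem{Juhasz} A.~Juh\'asz, \emph{Floer homology and surface decompositions}, Geom. Topol. 12 (2008).

\bibitem{KM} P.~B. Kronheimer and T.~S. Mrowka, \emph{Khovanov homology is an unknot-detector}, Publ. Math. Inst. Hautes \'Etudes Sci. 113 (2011).

\bibitem{Lee} E.~S. Lee, \emph{An endomorphism of the Khovanov invariant}, Adv. Math. 197 (2005).

\bibitem{Lickorish} W.~B.~R. Lickorish, \emph{A finite set of generators for the homeotopy group of a 2-manifold}, Proc. Cambridge Philos. Soc. 60 (1964).

\bibitem{MO} C.~Manolescu and P.~Ozsv\'ath, \emph{On the Khovanov and knot Floer homologies of quasi-alternating links}, Proceedings of G\"okova Geometry-Topology Conference 2007.

\bibitem{Martin} G.~Martin, \emph{Khovanov homology detects $T(2,6)$}, arXiv:2005.02893.

\bibitem{MP} S.~Matveev and M.~Polyak, \emph{A geometrical presentation of the surface mapping class group and surgery}, Comm. Math. Phys. 160 (1994).

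\bibitem{Murasugi} K.~Murasugi, \emph{On the signature of links}, Topology 9 (1970).

\bibitem{OSlinks} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks, link invariants and the multi-variable Alexander polynomial}, Algebr. Geom. Topol. 8 (2008).

\bibitem{OSnorm} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Link Floer homology and the Thurston norm}, J. Amer. Math. Soc. 21 (2008).

\bibitem{Purcell} J.~S. Purcell, \emph{An introduction to fully augmented links}, Contemp. Math. 541 (2011).

\bibitem{Shumakovitch} A.~N. Shumakovitch, \emph{Torsion of Khovanov homology}, Fund. Math. 225 (2014).

\bibitem{Traldi} L.~Traldi, \emph{Conway's potential function and its Taylor series}, Kobe J. Math. 5 (1988).

\bibitem{Whitney} H.~Whitney, \emph{Congruent graphs and the connectivity of graphs}, Amer. J. Math. 54 (1932).

\bibitem{XZ} Y.~Xie and B.~Zhang, \emph{Classification of links with Khovanov homology of minimal rank}, arXiv:1909.10032.

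\end{thebibliography}

\end{document}
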